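\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{Thm}{Theorem}
\renewcommand{\theThm}{\Alph{Thm}}
\theoremstyle{definition}
\newtheorem{nonsec}[equation]{}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\Bb}{\overline B}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Per}{Per}

\begin{document}
\title{Rectifiability of $p$-harmonic measure for $p>n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an arbitrary open set in $\R^n$, $n\ge2$, and $p>n$, we prove that the whole $p$-harmonic measure, its singular part included, is carried by countably many Lipschitz images of $\R^{n-1}$. This strengthens the $\sigma$-finiteness theorem of Akman, Lewis and Vogel. We also show that the result fails for every $1<p\le n$.
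\end{abstract}
\maketitle

\section{Introduction}

The size and the shape of the sets which carry harmonic measure are classical subjects of geometric function theory. In the plane, the work of N.~G.~Makarov \cite{Mak}, P.~W.~Jones and T.~Wolff \cite{JW,Wo} shows that there is always a carrier of $\sigma$-finite length. Such a carrier may have nothing to do with curves of finite length. For instance, the harmonic measure of the von Koch snowflake is singular with respect to length \cite{GM}, and so it vanishes on every rectifiable curve by a theorem of C.~J.~Bishop and Jones \cite{BJ}.

We study the corresponding question for the $p$-Laplace equation, $1<p<\infty$. Let $D\subset\R^n$, $n\ge2$, be open. Let $u\in W^{1,p}_{\rm loc}(D)$ be continuous, non-negative and $p$-harmonic in $\Omega=\{u>0\}$. There is a Radon measure $\mu$ on $D\cap\pa\Omega$ such that
\begin{equation}\label{eq:mu}
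\int|\nabla u|^{p-2}\nabla u\cdot\nabla\varphi\,dx=-\int\varphi\,d\mu,\qquad\varphi\in C_0^\infty(D),
\end{equation}
see \cite[Ch.~21]{HKM}. It is called the {\it $p$-harmonic measure} associated with $u$. Its size was studied in the plane by B.~Bennewitz, J.~L.~Lewis, K.~Nystr\"om and P.~Poggi-Corradini \cite{BL,LNP,Le}, and in space by Lewis, Nystr\"om and A.~Vogel \cite{LNV}. For general open sets, M.~Akman, Lewis and Vogel proved the following theorem, which they later extended to more general equations \cite{ALV2}. Here $\cH^m$ denotes the $m$-dimensional Hausdorff measure.

\begin{Thm}[\cite{ALV}]\label{thm:A}
If $p>n$, then $\mu$ is carried by a set of $\sigma$-finite $\cH^{n-1}$-measure.
\end{Thm}

This leaves open the geometric structure of the carrier. Following H.~Federer \cite[3.2.14]{Fe}, we call a measure on $\R^n$ {\it $m$-rectifiable} if it vanishes outside a countable union of images of Lipschitz maps $\R^m\to\R^n$. Absolute continuity with respect to $\cH^m$ is not a part of the definition. For harmonic measure the following result is known, and the snowflake shows that its hypothesis of absolute continuity is needed.

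\begin{Thm}[\cite{AHM}]\label{thm:B}
Let $E$ be a subset of the boundary of a domain in $\R^n$ with $\cH^{n-1}(E)<\infty$. If the restriction of harmonic measure to $E$ is absolutely continuous with respect to $\cH^{n-1}$, then it is $(n-1)$-rectifiable.
\end{Thm}

Our aim is to decide for which $p$ the $p$-harmonic measure is always rectifiable. The main result says that for $p>n$ no hypothesis is needed, either on the set or on the measure.

\begin{thm}\label{thm:main}
Let $2\le n<p<\infty$. Then every $p$-harmonic measure in $\R^n$ is $(n-1)$-rectifiable.
\end{thm}

Finitely many rectifiable arcs can be joined by segments. In the plane we therefore obtain the following statement, which applies to the snowflake as well.

\begin{cor}
Let $n=2$ and $p>2$. For every compact set $E\subset D$ and every $\ep>0$ there is a curve $\Gamma$ of finite length with $\mu(E\setminus\Gamma)<\ep$.
\end{cor}

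The difficulty in Theorem \ref{thm:main} lies in the singular part of $\mu$. This part is all of $\mu$ for the snowflake \cite{BL} and for corner Cantor sets \cite{ALV2}, and it can be present when the boundary is flat in the sense of Reifenberg and has locally finite area \cite{Ak}. Smallness of a set in terms of $\cH^{n-1}$ does not place it in a Lipschitz image of $\R^{n-1}$; see the example of G.~Alberti and M.~Cs\"ornyei reported in \cite[Section 1]{BS}.

Our second result shows that the range of exponents is exact. For $p=2$, the existence of non-rectifiable harmonic measures in all dimensions also follows from the recent examples of I.~Guill\'en-Mola \cite{Gu}, which have packing dimension $n$.

\begin{thm}\label{thm:sharp}
Let $n\ge2$ and $1<p\le n$. Then there is a non-zero $p$-harmonic measure in $\R^n$ which vanishes on every Lipschitz image of $\R^{n-1}$.
\end{thm}

To prove Theorem \ref{thm:main} we need a way of producing Lipschitz images which carry singular measures. By a {\it tree of balls} we mean a sequence $\cB_0,\cB_1,\dots$ of finite families of closed balls in $\R^n$, where each ball in $\cB_{g+1}$ is assigned a parent in $\cB_g$ which contains it and has at least twice its radius. We write $x_B$ and $r_B$ for the centre and the radius of $B$.

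\begin{thm}\label{thm:tree}
Let $m,N\ge1$ be integers and let $(\cB_g)$ be a tree of balls. Suppose that the children of each ball can be divided into at most $N$ groups so that, within each group, the balls $\frac14B$ are disjoint and the set of centres has a $2$-bi-Lipschitz embedding into $\R^m$. If
\begin{equation}\label{eq:sum}
\sum_{g=0}^\infty\Big(\sum_{B\in\cB_g}r_B^m\Big)^{1/m}<\infty,
\end{equation}
then every finite Borel measure on $Y=\bigcap_g\bigcup_{B\in\cB_g}B$ is $m$-rectifiable.
\end{thm}

The closest earlier result is the square packing theorem of M.~Badger and R.~Schul \cite[Theorem 2.5]{BS}, where a condition similar to \eqref{eq:sum} is expressed by the largest number of children and the largest diameter in each generation. In Theorem \ref{thm:tree} a ball may have any number of children, of any sizes, as long as they are arranged along a bounded number of sheets. This allows us to skip the scales at which $u$ is nearly affine. We then show that $\mu$ gains density fast enough at the remaining scales to give \eqref{eq:sum}.

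Three earlier ideas enter this second step. The first is the subsolution property of $\log|\nabla u|$, which underlies the work of Lewis and his coauthors cited above. The second is the Reifenberg construction with square-summable errors of T.~Toro \cite{To} and G.~David and Toro \cite{DT}. The third is the representation of the flux by a measure on curves, which we take from S.~K.~Smirnov \cite{Sm}. For $p=2$, such a measure on gradient trajectories, together with the length $u/|\nabla u|$ and the parameter $\log u$, appears in the recent work of Badger and R.~Jain \cite{BaJ} on the dimension of harmonic measure.

Section 2 collects the known facts that we use. Section 3 is purely geometric and contains the proof of Theorem \ref{thm:tree}. In Section 4 we estimate the Hessian of $u$, and in Section 5 we use these estimates to find approximating hyperplanes. Theorems \ref{thm:main} and \ref{thm:sharp} are proved in Section 6, which ends with an open problem.

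\section{Notation and preliminary results}

Open and closed balls are denoted by $B(x,r)$ and $\Bb(x,r)$, and $tB$ is the ball concentric with $B$ of radius $tr_B$. We put $r_k=2^{-k}$. The notation $a\lesssim b$, or $a=O(b)$, means $|a|\le Cb$, where $C$ depends only on $n$ and $p$ unless we say otherwise. Except in Theorem \ref{thm:tree} and its proof, $m=n-1$. For an affine function $b$ we write
$$\|b\|_{x,r}=|\nabla b|+|b(x)|/r.$$

\begin{nonsec}{\bf Basic estimates.}
Let $p>n$ and set
$$\Lambda(x,r)=\frac1r\max_{\Bb(x,r)}u.$$
The following facts can be found in \cite[Section 2]{ALV}. If $x\in\pa\Omega$ and $\Bb(x,4r)\subset D$, then
\begin{gather}
\mu(B(x,r/2))\lesssim r^m\Lambda(x,r)^{p-1}\lesssim\mu(B(x,2r)),\label{eq:growth}\\
\int_{B(x,r/2)}|\nabla u|^p\,dy\lesssim r^n\Lambda(x,r)^p.\label{eq:cacc}
\end{gather}
The gradient of $u$ is continuous in $\Omega$, and $u$ is smooth where $u>0$ and $\nabla u\ne0$. By the interior gradient estimate and Harnack's inequality, there is $\theta=\theta(n,p)\in(0,1)$ such that, whenever $B(y,R)\subset\Omega$,
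\begin{equation}\label{eq:holder}
|\nabla u(z)-\nabla u(z')|\lesssim u(y)R^{-1-\theta}|z-z'|^\theta,\qquad z,z'\in B(y,R/8).
\end{equation}
\end{nonsec}

\begin{nonsec}{\bf The linearized operator.}
At the points of $\Omega$ where $\nabla u\ne0$ we define
$$\lambda=|\nabla u|,\qquad\nu=\frac{\nabla u}{\lambda},\qquad\rho=\frac u\lambda,\qquad\kappa=\frac{\rho\,|\nabla^2u|}{\lambda}.$$
Thus $\rho(z)$ is the distance from $z$ to the hyperplane on which the first order Taylor polynomial of $u$ at $z$ vanishes, and $\kappa(z)$ is the size of the Hessian at that scale. Let $\Phi=|\nabla u|^{p-2}\nabla u$ in $\Omega$ and $\Phi=0$ elsewhere. Put
$$A=\lambda^{p-2}\big(I+(p-2)\nu\otimes\nu\big),\qquad\cL f=\Div(A\nabla f).$$
Then $A\nabla u=(p-1)\Phi$, and the partial derivatives of $u$ satisfy $\cL u_k=0$.
\end{nonsec}

The next computation is taken from \cite[Section 2]{ALV}. We repeat it because we need the full Hessian on the right.

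\begin{lem}\label{lem:sub}
If $p>n$, then $\cL\log\lambda\ge c_0\lambda^{p-4}|\nabla^2u|^2$, where $c_0=c_0(n,p)>0$.
\end{lem}

\begin{proof}
Choose coordinates with $\nu=e_1$ at the given point, and let $S=\sum_{i,k\ge2}u_{ik}^2$. From $\cL u_k=0$ we get
\begin{align*}
\cL\log\lambda&=\lambda^{-2}\Big(\sum_{k\ge2}A\nabla u_k\cdot\nabla u_k-A\nabla u_1\cdot\nabla u_1\Big)\\
&=\lambda^{p-4}\Big(S+(p-2)\sum_{k\ge2}u_{1k}^2-(p-1)u_{11}^2\Big).
\end{align*}
The equation reads $(p-1)u_{11}=-\sum_{k\ge2}u_{kk}$, whence $(p-1)u_{11}^2\le\frac{n-1}{p-1}S$. Since $p>n\ge2$, the assertion follows.
\end{proof}

We also need Smirnov's decomposition theorem, in the following form.

\begin{lem}[{\cite[Theorem C]{Sm}}, see also \cite{PS}]\label{lem:Sm}
Let $V$ be an integrable Borel vector field on $\R^n$ with compact support, whose divergence is a finite signed measure. Then there is a finite measure $P$ on the oriented arcs of finite length with the following properties.
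\begin{enumerate}
\item Almost every arc satisfies $V\ne0$ and has unit tangent $V/|V|$ at almost all of its points.
\item $\int\big(\int_\Gamma f\,ds\big)dP(\Gamma)\le\int f|V|\,dx$ for every Borel function $f\ge0$.
\item The distribution of the terminal points is the negative part of $\Div V$.
\end{enumerate}
\end{lem}

\section{Lipschitz images and trees of balls}

A function of bounded variation is approximately differentiable almost everywhere \cite[Theorem 3.83]{AFP}. Its domain is therefore covered, up to a null set, by countably many sets on which it is Lipschitz \cite[3.1.8]{Fe}. It follows that the image of Lebesgue measure under a map $f\in BV((0,1)^m;\R^n)$ is $m$-rectifiable. We shall construct such a map. For a convex polytope $V\subset\R^m$, let $|V|$ be its volume and $\Per V=\cH^{m-1}(\pa V)$.

\begin{lem}\label{lem:cells}
Let $V\subset\R^m$ be a convex polytope and let $w_1,\dots,w_q$ be positive numbers with sum $|V|$.
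\begin{enumerate}
\item $V$ can be divided into convex polytopes $V_i$ with $|V_i|=w_i$ and
$$\sum_i\Per V_i\le\Per V+2mq|V|^{1-1/m}.$$
\item Given distinct points $y_1,\dots,y_q\in\R^m$, one can divide $V$ into convex polytopes $V_i$ with $|V_i|=w_i$ and
$$\sum_{i<j}|y_i-y_j|\,\cH^{m-1}(V_i\cap V_j)\le\diam\{y_1,\dots,y_q\}\,\Per V.$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) Cut $V$ by hyperplanes perpendicular to a diameter. A section of area $a$ and the two ends of the diameter span a double cone of volume $a\diam(V)/m$ inside $V$. Since $\diam V\ge|V|^{1/m}$, we have $a\le m|V|^{1-1/m}$.

(2) By the theorem on power diagrams with prescribed volumes \cite{AHA}, there are numbers $c_i$ such that the cells
$$V_i=\{\xi\in V:\xi\cdot y_i-c_i\ge\xi\cdot y_j-c_j\text{ for all }j\}$$
have volumes $w_i$. On a face shared with $V_j$, the outer normal of $V_i$ is $(y_j-y_i)/|y_j-y_i|$. Apply the divergence theorem to the constant field $y_i-y_1$ in $V_i$ and sum over $i$. This shows that the sum in (2) equals $\sum_i\int_{V_i\cap\pa V}(y_i-y_1)\cdot\mathbf n\,d\cH^{m-1}$, where $\mathbf n$ is the outer normal of $V$.
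\end{proof}

\begin{nonsec}{\bf Proof of Theorem \ref{thm:tree}.}
Here constants depend on $m$, $n$ and $N$. Let $\eta$ be a probability measure on $Y$. The infinite branches of the tree form a compact space, which maps continuously onto $Y$ by K\"onig's lemma. Lift $\eta$ to this space, and let $w_B$ be the mass of the branches through $B$. We discard the balls with $w_B=0$. After subdividing the groups, we may assume that in each group of children of $B$ the centres form a set of diameter at most $r_B/40$. The number of groups remains bounded.

We attach to each ball $B$ a convex polytope $V_B$ of volume $w_B$. For $\cB_0$ we cut $[0,1]^m$ into slabs. Given $V_B$, we first use Lemma \ref{lem:cells} (1) to divide it into polytopes $V'$, one for each group of children, with volumes equal to the masses of the groups. Then
\begin{equation}\label{eq:first}
\sum_{V'}\Per V'\le\Per V_B+Cw_B^{1-1/m}.
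\end{equation}
Let $B_1,\dots,B_q$ be the group corresponding to $V'$, and let $y_i\in\R^m$ be the images of the centres under the embedding. We divide $V'$ into polytopes $V_{B_i}$ by Lemma \ref{lem:cells} (2). With $a_{ij}=\cH^{m-1}(V_{B_i}\cap V_{B_j})$ we have
\begin{equation}\label{eq:second}
\sum_{i<j}|x_{B_i}-x_{B_j}|\,a_{ij}\le\frac{r_B}{10}\Per V'.
\end{equation}
Disjointness gives $r_{B_i}+r_{B_j}\le4|x_{B_i}-x_{B_j}|\le r_B/10$ for $i\ne j$. If $q\ge2$, it follows that
$$\sum_ir_{B_i}\Per V_{B_i}\le\Big(\frac4{10}+\frac1{10}\Big)r_B\Per V'=\frac{r_B}2\Per V'.$$
For $q=1$ the same bound holds because $r_{B_1}\le r_B/2$.

Put $T_g=\sum_{B\in\cB_g}r_B\Per V_B$, and let $S_g$ be the $g$th term of \eqref{eq:sum}. H\"older's inequality gives $\sum_{B\in\cB_g}r_Bw_B^{1-1/m}\le S_g$. By \eqref{eq:first} we obtain
$$T_{g+1}\le\tfrac12T_g+CS_g,$$
and hence $\sum_gT_g<\infty$.

Define $f_g=x_B$ on $V_B$ for $B\in\cB_g$. On $V'$ the function $f_{g+1}-f_g$ is bounded by $r_B$, and its jumps inside $V'$ are controlled by \eqref{eq:second}. Its total variation is therefore at most $C(T_g+S_g)$. Consequently $f_g$ converges, uniformly outside a null set, to a map $f$ of bounded variation. The image of Lebesgue measure under $f_g$ is $\sum_{B\in\cB_g}w_B\delta_{x_B}$, which tends weakly to $\eta$. Thus $\eta$ is the image of Lebesgue measure under $f$. \hfill$\Box$
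\end{nonsec}

The embeddings required in Theorem \ref{thm:tree} will come from the next lemma, a discrete version of the construction in \cite{To,DT}. We include a proof because our hyperplanes are oriented, and only those with similar orientations can be compared.

\begin{lem}\label{lem:Reif}
There is $\ep=\ep(n)\in(0,1/10)$ with the following property. Let $X\subset\R^n$ be finite and let $k_1$ be an integer. Suppose that for each $x\in X$ we are given an integer $k(x)\ge k_1$ and, for $k_1\le k\le k(x)$, a number $\alpha_k(x)\ge0$ and an affine function $b_k^x$ whose gradient $\nu_k^x$ is a unit vector. Assume that
\begin{enumerate}
\item[(a)] $\sum_k\alpha_k(x)^2\le\ep^2$;
\item[(b)] $|b_k^x(x)|\le3r_k$, and $\|b_k^x-b_{k+1}^x\|_{x,r_k}\le\alpha_k(x)$ if $k<k(x)$;
\item[(c)] $\|b_k^x-b_k^y\|_{x,r_k}\le\alpha_k(x)+\alpha_k(y)$ whenever both functions are defined, $|x-y|\le40r_k$ and $\nu_k^x\cdot\nu_k^y\ge0$;
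\item[(d)] $r_{k(x)}/\ep\le|x-y|\le r_{k_1}$ and $\nu_{k_1}^x\cdot\nu_{k_1}^y\ge0$ for distinct $x,y\in X$.
\end{enumerate}
Then $X$ has a $2$-bi-Lipschitz embedding into $\R^{n-1}$.
\end{lem}

\begin{proof}
Let $X_k=\{x\in X:k(x)\ge k\}$. The condition $\nu_k^x\cdot\nu_k^y\ge0$ in (c) holds automatically for $x,y\in X_k$ with $|x-y|\le40r_k$. Indeed, it holds for $k=k_1$, and if it holds for $k-1$, then (b) and (c) give $|\nu_k^x-\nu_k^y|\le4\ep$.

Fix $k$, and take a smooth partition of unity $(\psi_i)$ on $\R^n$ with supports of diameter at most $r_k$, bounded overlap, and $|\nabla^j\psi_i|\lesssim r_k^{-j}$ for $j=1,2$. If the support of $\psi_i$ meets $B(x,10r_k)$ for some $x\in X_k$, choose such an $x$ with the least $\alpha_k(x)$ and put $b_i=b_k^x$. Otherwise put $b_i=0$. Let $h_k=\sum_i\psi_ib_i$. By (c) and the choice of $b_i$, for each $x\in X_k$ we have
\begin{equation}\label{eq:h}
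|\nabla^j(h_k-b_k^x)|\lesssim\alpha_k(x)r_k^{1-j}\quad\text{in }B(x,10r_k),\qquad j=0,1,2.
\end{equation}

For $x\in X$, let $x_{k(x)+1}$ be the projection of $x$ to the hyperplane $\{b_{k(x)}^x=0\}$, and define
$$x_k=x_{k+1}-h_k(x_{k+1})\nabla h_k(x_{k+1}),\qquad k=k(x),\dots,k_1.$$
Put $\alpha_{k(x)+1}(x)=0$. We claim that $|x_{k+1}-x|\le4r_k$ and
\begin{equation}\label{eq:heights}
|b_k^x(x_k)|\lesssim\alpha_k(x)r_k,\qquad|b_k^x(x_{k+1})|\lesssim(\alpha_k(x)+\alpha_{k+1}(x))r_k.
\end{equation}
We use downward induction on $k$. The bound $|x_{k+1}-x|\le4r_k$ and \eqref{eq:h} give the first inequality. The second is trivial for $k=k(x)$, and otherwise follows from (b) and the first one for $k+1$. It yields $|x_k-x_{k+1}|\lesssim\ep r_k$, so that
\begin{equation}\label{eq:move}
|x_k-x|\le3r_{k(x)}+C\ep r_k.
\end{equation}
For small $\ep$ this continues the induction.

Now let $x\ne y$, and choose $l\ge k_1$ with $r_l/2<|x-y|\le r_l$. By (d) we have $r_{k(x)},r_{k(y)}\le\ep r_l$. For $k\le l$ put $v_k=x_k-y_k$ and $\delta_k=\alpha_k(x)+\alpha_k(y)$. Then \eqref{eq:move} gives $|v_l|=(1+O(\ep))|x-y|$. We show that
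\begin{equation}\label{eq:normal}
|\nu_k^x\cdot v_k|\lesssim\delta_k|v_k|,\qquad k_1\le k\le l.
\end{equation}
For $k=l$ this follows from \eqref{eq:heights} and (c). Let $k<l$ and assume \eqref{eq:normal} for $k+1$. Write $v=v_{k+1}$ and $\delta=\delta_k+\delta_{k+1}$. The vector $v_k$ is the mean value of
$$v-(\nabla h_k\cdot v)\nabla h_k-h_k\nabla^2h_k\,v$$
over the segment $[x_{k+1},y_{k+1}]\subset B(x,10r_k)$. From \eqref{eq:h} alone we get $|\nu_k^x\cdot v_k|\lesssim\delta_k|v|$. Moreover, $|\nu_k^x\cdot v|\lesssim\delta|v|$ by the induction hypothesis and (b), and $|h_k|\lesssim\delta r_k$ on the segment by \eqref{eq:h}, \eqref{eq:heights} and (c). Hence the components of $v_k$ and $v$ orthogonal to $\nu_k^x$ differ by $O(\delta^2|v|)$, and
$$|v_k|=(1+O(\delta^2))|v_{k+1}|.$$
In particular $|v_k|\ge|v|/2$ for small $\ep$, which proves \eqref{eq:normal} with a constant independent of $k$.

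Multiplying these relations and using (a), we find $|v_{k_1}|=(1+O(\ep))|x-y|$. Fix $x^*\in X$. All the vectors $\nu_{k_1}^x$ are within $2\ep$ of $\nu_{k_1}^{x^*}$. By \eqref{eq:normal}, the map $x\mapsto x_{k_1}$ followed by the orthogonal projection along $\nu_{k_1}^{x^*}$ is $(1+C\ep)$-bi-Lipschitz.
\end{proof}

\section{Hessian estimates}

In this section and the next, $p>n$. Theorem \ref{thm:main} is local, so after a translation and a scaling we assume that
$$0\in\pa\Omega,\qquad\Bb(0,200)\subset D,\qquad u\le1\ \text{ in }\Bb(0,200),$$
and we study $\mu$ on $Z=\pa\Omega\cap B(0,1)$. Let
$$G=\{y\in\Omega\cap B(0,4):\nabla u(y)\ne0\},$$
and let $M$ be the measure $\lambda^{p-1}\rho^{-1}dy$ on $G$. Note that $\kappa^2dM=u\lambda^{p-4}|\nabla^2u|^2dy$.

\begin{lem}\label{lem:energy}
There is $\gamma=\gamma(n,p)\in(0,1/32]$ such that the measure $d\omega=\kappa^2\lambda^{-\gamma}dM$ satisfies
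$$\omega(B(x,r))\lesssim r^m\Lambda(x,4r)^{p-1-\gamma}$$
for $x\in\pa\Omega\cap\Bb(0,5)$ and $0<r\le10$. In particular, $\omega(G)<\infty$.
\end{lem}

\begin{proof}
Let $\gamma=\min\{1/32,\,(p-2)/2,\,c_0/(4(p-1))\}$ and $v=\log\lambda$. We use three auxiliary functions. Let $\varphi\in C_0^\infty(B(x,2r))$ satisfy $0\le\varphi\le1$, $\varphi=1$ in $B(x,r)$ and $|\nabla\varphi|\lesssim1/r$. Let $j$ be smooth and convex on $[0,\infty)$, with $j=0$ near $0$ and $0\le j'\le1$. Let $\psi(t)=\chi(t)e^{-\gamma t}$, where $\chi:\R\to[0,1]$ is smooth, non-decreasing and zero near $-\infty$. Then $\psi'\ge-\gamma\psi$.

The function $\varphi^2j(u)\psi(v)$ has compact support in $\{u>0,\nabla u\ne0\}$. Put
$$I=\int\varphi^2j(u)\psi(v)\lambda^{p-4}|\nabla^2u|^2dy<\infty.$$
Lemma \ref{lem:sub} and an integration by parts give $c_0I\le I_1+I_2+I_3$, where
\begin{align*}
I_1&=-\int\varphi^2j\psi'\,A\nabla v\cdot\nabla v\le\gamma(p-1)I\le\frac{c_0}4I,\\
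I_2&=-2\int\varphi j\psi\,A\nabla v\cdot\nabla\varphi\le\frac{c_0}4I+C\int u\lambda^{p-2-\gamma}|\nabla\varphi|^2,\\
I_3&=-(p-1)\int\varphi^2j'\psi\,\Phi\cdot\nabla v.
\end{align*}
Let $\Psi=\int_v^\infty\psi(t)\,dt$. This function is constant near the critical points of $u$, so it is smooth in $\Omega$. It satisfies $\nabla\Psi=-\psi\nabla v$ and $0\le\Psi\le\lambda^{-\gamma}/\gamma$. Testing the equation $\Div\Phi=0$ in $\Omega$ with $\varphi^2j'(u)\Psi$, we obtain
$$I_3=-(p-1)\int\Psi\big(\varphi^2j''\lambda^p+j'\Phi\cdot\nabla\varphi^2\big)\le C\int\lambda^{p-1-\gamma}|\nabla\varphi|.$$
By H\"older's inequality and \eqref{eq:cacc}, $I\lesssim r^m\Lambda(x,4r)^{p-1-\gamma}$. Let $j(t)\to t$ and $\chi\to1$, and apply Fatou's lemma.
\end{proof}

\begin{nonsec}{\bf Steep and shallow points.}
For $y\in G$ define
$$L(y)=\sup\big(\{1\}\cup\{\Lambda(x,r):x\in\pa\Omega\cap\Bb(0,5),\ |x-y|<r\le1\}\big).$$
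This function is finite and lower semicontinuous. By considering a nearest boundary point we see that
\begin{equation}\label{eq:uLd}
u(y)\le L(y)\dist(y,\pa\Omega).
\end{equation}
With $\theta$ as in \eqref{eq:holder}, put
$$N_0=1+1/\theta,\qquad\sigma=\frac1{32(nN_0+m+p)}.$$
We call $y\in G$ {\it steep} if $\lambda(y)\ge L(y)^{1-\sigma}$, and {\it shallow} otherwise. Let $G_0$ be the set of shallow points. It contains all points of $G$ with $\lambda<1$.
\end{nonsec}

The next two lemmas explain this distinction. On the shallow set the weight $\lambda^{-\gamma}$ can be dropped, while at steep points $\kappa$ obeys a pointwise bound.

\begin{lem}\label{lem:shallow}
$\int_{G_0}\kappa^2dM<\infty$.
\end{lem}

\begin{proof}
Let $T\ge1$. For $x\in\pa\Omega\cap\Bb(0,5)$, let $t(x)$ be the largest $t\in(0,1]$ with $\Lambda(x,t)\ge T$, if there is one. The balls $B(x,t(x))$ cover $\{L>T\}$, and $\Lambda(x,40t(x))\le T$. Choose points $x_i$, with $t_i=t(x_i)$, such that the balls $B(x_i,2t_i)$ are disjoint and the balls $B(x_i,10t_i)$ cover $\{L>T\}$. By Lemma \ref{lem:energy} and \eqref{eq:growth},
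$$\omega(\{L>T\})\lesssim\sum_it_i^mT^{p-1-\gamma}\lesssim T^{-\gamma}\sum_i\mu(B(x_i,2t_i))\le T^{-\gamma}\mu(B(0,7)).$$
Hence $L^{\gamma(1-\sigma)}$ is $\omega$-integrable. On $G_0$ we have $\kappa^2dM=\lambda^\gamma d\omega\le L^{\gamma(1-\sigma)}d\omega$.
\end{proof}

\begin{lem}\label{lem:mean}
There is $c=c(n,p)>0$ with the following property. Let $y\in B(0,3)$ be steep, $t=c\rho(y)L(y)^{-N_0\sigma}$ and $B_y=B(y,t)$. Then $B_y\subset G$, the functions $\lambda$ and $\rho$ are comparable in $B_y$ to their values at $y$, and
$$\kappa(y)^2\lesssim t^{-n}\int_{B_y}\kappa^2dz.$$
\end{lem}

\begin{proof}
Let $L=L(y)$ and $R=\rho(y)L^{-\sigma}$. Steepness and \eqref{eq:uLd} give $R\le\dist(y,\pa\Omega)<3$. By \eqref{eq:holder}, the H\"older seminorm $[\nabla u]_\theta$ on $B(y,R/8)$ is $O(\lambda(y)L^\sigma R^{-\theta})$. We have $t=cRL^{-\sigma/\theta}$. So for small $c\le1/8$ we get $t^\theta[\nabla u]_\theta\le\lambda(y)/2$, and then also $|u-u(y)|\le u(y)/2$ in $B_y$. This proves the first two assertions.

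After scaling $B_y$ to the unit ball, the matrix $A/\lambda(y)^{p-2}$ is uniformly elliptic and has bounded $C^\theta$-norm. Apply the interior gradient estimate \cite[Theorems 8.17 and 8.32]{GT} to the solutions $u_k$, with their mean values subtracted. Together with Poincar\'e's inequality it gives $|\nabla^2u(y)|^2\lesssim t^{-n}\int_{B_y}|\nabla^2u|^2dz$, as required.
\end{proof}

\begin{nonsec}{\bf Flatness numbers.}
Let $x\in Z$, $K\ge1$ and $8Kr_k\le1$. A point $y$ is {\it admissible} for $(x,k,K)$ if it is steep and
$$|y-x|<Kr_k,\qquad\rho(y)\ge10^{-4}L(y)^{-\sigma}r_k.$$
Let $\beta_k^K(x)$ be the supremum of $\min\{1,\kappa(y)\}$ over the admissible points, and let it be $0$ if there are none. This is a lower semicontinuous function of $x$. We also put
$$L_k(x)=\max\Big\{1,\max_{r_k\le s\le1}\Lambda(x,s)\Big\},$$
which is non-decreasing in $k$.
\end{nonsec}

\begin{lem}\label{lem:beta}
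For every $K\ge1$ the following hold.
\begin{enumerate}
\item If $\beta_k^K(x)>0$, then $\mu(B(x,2Kr_k))\ge c(n,p,K)\,r_k^mL_k(x)^{(p-1)/2}$.
\item $\sum_k\beta_k^K(x)^2L_k(x)^{-1/4}<\infty$ for $\mu$-almost every $x\in Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Constants may now depend on $K$. Let $y$ be admissible, $r=r_k$ and $L=L(y)$. By the definition of $L$ we have $\Lambda(x,s)\le L$ for $Kr\le s\le1$, and therefore $L_k(x)\le KL$. Also
$$10^{-4}L^{1-2\sigma}r\le\lambda(y)\rho(y)=u(y)\le Kr\Lambda(x,Kr)\le KrL.$$
It follows that
\begin{equation}\label{eq:compare}
L^{1/2}\lesssim\Lambda(x,Kr)\le L_k(x)\lesssim L,\qquad L^{-\sigma}\lesssim\rho(y)/r\lesssim L^\sigma.
\end{equation}
Assertion (1) is now a consequence of \eqref{eq:growth}.

Recall that $d\omega=\kappa^2\lambda^{p-1-\gamma}\rho^{-1}dz$. Lemma \ref{lem:mean}, steepness, \eqref{eq:compare} and the choice of $\gamma$ and $\sigma$ give
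$$\kappa(y)^2\lesssim\frac{L^{nN_0\sigma}\,\omega(B_y)}{\rho(y)^m\lambda(y)^{p-1-\gamma}}\lesssim\frac{L^{1/16}\,\omega(B_y)}{r^mL^{p-1}}\lesssim\frac{L^{1/16}\,\omega(B_y)}{\mu(B(x,4Kr))}.$$
In the last step we used \eqref{eq:growth} and $\Lambda(x,8Kr)\le L$. Put $\phi_k=\min\{\rho/r_k,r_k/\rho\}$. By \eqref{eq:compare} we have $L_k(x)^{-1/4}\lesssim L^{-1/8}$, and $L^{-1/16}\lesssim\phi_k$ in $B_y$. Since $x\notin B_y$, we also have $B_y\subset B(x,2Kr)$. Taking the supremum over $y$, we arrive at
$$\beta_k^K(x)^2L_k(x)^{-1/4}\lesssim\frac1{\mu(B(x,4Kr_k))}\int_{B(x,2Kr_k)}\phi_k\,d\omega.$$
If $|x-z|<2Kr_k$, then $B(z,2Kr_k)\subset B(x,4Kr_k)$. By Fubini's theorem, the $\mu$-integral of the right side over $Z$ is thus at most $\int\phi_k\,d\omega$. Since $\sum_k\phi_k\le4$ and $\omega(G)<\infty$, assertion (2) follows.
\end{proof}

\section{Gradient trajectories}

For $z\in G$ we consider the normalized Taylor polynomial
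$$b_z(y)=\rho(z)+\nu(z)\cdot(y-z).$$
The functions $b_k^x$ of Lemma \ref{lem:Reif} will be of this form, with $z$ on a trajectory of $-\nabla u$ that ends at $x$. We begin by comparing these functions at nearby points.

Let $K_1=2000$, and let $W(z)$ be the set of $y\in G$ such that
$$|y-z|<K_1\rho(z),\qquad\frac12\le\frac{\lambda(y)}{\lambda(z)}\le2,\qquad\frac18\le\frac{\rho(y)}{\rho(z)}\le4K_1.$$
Define non-negative functions $a$ and $\zeta$ on $G$ by
\begin{align*}
a(z)^2&=\frac1{\rho(z)}\int_{W(z)}\frac{\kappa(y)^2\,dy}{|y-z|^{n-1}},\\
\zeta(z)^2&=\kappa(z)^2\,\mathbf 1_{G_0}(z)+\frac1{\rho(z)}\int_{W(z)\cap G_0}\frac{\kappa(y)^2\,dy}{|y-z|^{n-1}}.
\end{align*}
If $y\in W(z)$, then $|z-y|\lesssim\rho(y)$ and $\lambda(z)^{p-1}\rho(z)^{-2}\lesssim\lambda(y)^{p-1}\rho(y)^{-2}$. Fubini's theorem and Lemma \ref{lem:shallow} therefore give
\begin{equation}\label{eq:zeta}
\int\zeta^2dM\lesssim\int_{G_0}\kappa^2dM<\infty.
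\end{equation}

\begin{lem}\label{lem:coh}
Let $0<r\le1/K_1$ and $z,z'\in G\cap B(0,2)$. Suppose that $\rho(z),\rho(z')\in[r/4,2r]$, $|z-z'|\le50r$ and $\nu(z)\cdot\nu(z')\ge0$. Then
$$\|b_z-b_{z'}\|_{z,r}\lesssim a(z)+a(z').$$
\end{lem}

\begin{proof}
The convex set $U(z)=\{y:|y-z|<K_1\rho(z),\ b_z(y)>\rho(z)/2\}$ contains $z$ and lies in $B(0,4)$. For $y\in U(z)$ put
$$J_z(y)^2=\frac1{\rho(z)}\int_{[z,y]\cap W(z)}\kappa^2ds.$$
In polar coordinates we see that $\int_{U(z)}J_z^2\,dy\lesssim r^na(z)^2$.

Consider an initial part of $[z,y]$ in $\Omega$ on which $|\nabla u-\nabla u(z)|\le\lambda(z)/(4K_1)$. There $|u-\lambda(z)b_z|\le u(z)/4$, so that $u\ge u(z)/4$ and this part lies in $W(z)$. Hence $|\nabla^2u|\lesssim\kappa\lambda(z)/\rho(z)$ on it, and the Cauchy--Schwarz inequality gives
$$|\nabla u-\nabla u(z)|\lesssim J_z(y)\lambda(z).$$
If $J_z(y)$ is smaller than a suitable constant, then by continuity this holds on the whole of $[z,y]$. In that case $y\in G$ and $\|b_y-b_z\|_{y,r}\lesssim J_z(y)$.

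The ball of radius $r$ about $z+100r(\nu(z)+\nu(z'))$ lies in $U(z)\cap U(z')$. It contains a point $y$ with $J_z(y)+J_{z'}(y)\lesssim a(z)+a(z')$. If $a(z)+a(z')$ is small, we compare both $b_z$ and $b_{z'}$ with $b_y$. Otherwise the assertion is trivial, because its left side is bounded.
\end{proof}

\begin{nonsec}{\bf Trajectories.}
By a {\it trajectory} we mean a curve $\Gamma:(\tau_0,\infty)\to G\cap B(0,2)$ of finite length with $\Gamma'=-\rho\nu$ and $\int\zeta^2d\tau<\infty$. Here functions are evaluated at $\Gamma(\tau)$, and a prime denotes $d/d\tau$. Along any solution of $\Gamma'=-\rho\nu$ we have $ds=\rho\,d\tau$ and
\begin{equation}\label{eq:ode}
u'=-u,\qquad|(\log\lambda)'|\le\kappa,\qquad|\nu'|\le\kappa,\qquad|\rho'+\rho|\le\kappa\rho.
\end{equation}
\end{nonsec}

\begin{lem}\label{lem:traj}
There is a finite measure $P$ on the trajectories ending in $Z$ whose terminal points have the distribution $\mu|_Z$.
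\end{lem}

\begin{proof}
Take $\chi\in C_0^\infty(B(0,2))$ with $0\le\chi\le1$ and $\chi=1$ in $B(0,1)$. By \eqref{eq:mu}, the field $V=-\chi\Phi$ has divergence $-\chi\mu-\nabla\chi\cdot\Phi$, which equals $-\mu$ in $B(0,1)$. Apply Lemma \ref{lem:Sm} and retain the arcs that end in $Z$. By \eqref{eq:zeta}, almost every arc lies in the support of $\chi$, has zero length outside $G$, has tangent $-\nu$ almost everywhere, and satisfies $\int\zeta^2\rho^{-1}ds<\infty$. It remains to see that the interior of such an arc lies in $G$.

On each subarc in $\Omega$ the function $u$ decreases strictly. Such a subarc cannot start from a zero of $u$, so $u>0$ except at the terminal point. Use $\tau=-\log u$ as the parameter. If an interior point were critical, there would be a subarc in $G$, with a bounded parameter interval, along which $\lambda\to0$. We may assume that $\lambda<1$ on it, and then $\kappa\le\zeta$. Thus $\int\kappa\,d\tau<\infty$ on this subarc, and $\log\lambda$ is bounded by \eqref{eq:ode}, a contradiction.
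\end{proof}

From now on $K=2K_1$ and $\beta_k=\beta_k^K$.

\begin{lem}\label{lem:planes}
Let $0<\ep_1\le1/100$ and $8Kr_{k_0}\le1$. Let $E\subset Z$. Suppose that each $x\in E$ is the terminal point of a trajectory of length greater than $r_{k_0}$, and that $\int\zeta^2d\tau\le\ep_1^2$ on its final part of length $r_{k_0}$. Then for $x\in E$ and $k\ge k_0$ there are affine functions $b_k^x$ with unit gradients and numbers $\zeta_k(x)\ge0$, with $\sum_k\zeta_k(x)^2\le2\ep_1^2$, such that the following holds. With
$$\alpha_k(x)=C_1\big(\beta_k(x)+\zeta_k(x)\big),\qquad C_1=C_1(n,p),$$
both inequalities of Lemma \ref{lem:Reif} {\rm(b)} are valid if $\beta_k(x)\le\ep_1$, and condition {\rm(c)} is valid if $\beta_k(x),\beta_k(y)\le\ep_1$.
\end{lem}

\begin{proof}
Fix a trajectory $\Gamma$ for $x$, and let $s(\tau)=\int_\tau^\infty\rho$ be the remaining length. Let $\Gamma_k$ be the part where $r_k/4\le s\le r_k$, and let $\zeta_k(x)^2=\int_{\Gamma_k}\zeta^2d\tau$. On the part where $r_k/2\le s\le r_k$, choose a point $z_k$ at which $\zeta^2$ does not exceed its mean value there with respect to $\tau$. We put $b_k^x=b_{z_k}$.

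Let $\beta=\beta_k(x)\le\ep_1$ and $r=r_k$. Shift the parameter so that $s(0)=r$. The main step is to prove that
\begin{equation}\label{eq:rho-s}
|\rho(\tau)-s(\tau)|\le r/10,\qquad\tau\ge0.
\end{equation}
Put $q(\tau)=e^{-\tau/2}r/100$. Let $y=\Gamma(\tau)$, $\tau\ge0$, be steep. Since this part of $\Gamma$ lies in $\Bb(x,r)$, we have
$$u(y)=e^{-\tau}u(\Gamma(0))\le e^{-\tau}r\Lambda(x,r)\le e^{-\tau}rL(y),$$
and so $\rho(y)\le e^{-\tau}rL(y)^\sigma$. If $y$ is not admissible for $(x,k,K)$, then also $\rho(y)<10^{-4}rL(y)^{-\sigma}$. The product of the two bounds gives $\rho(y)<q(\tau)$. Thus every point with $\rho>q$ is shallow or admissible, and
\begin{equation}\label{eq:kappa}
\kappa\le\beta+\zeta\quad\text{wherever }\rho>q.
\end{equation}

Let $h=\max\{\rho-q,0\}$. By \eqref{eq:ode} and \eqref{eq:kappa}, almost everywhere
$$|h'-s'|=|h'+\rho|\le(\beta+\zeta)\rho+q.$$
As $\Gamma$ has finite length, there are arbitrarily large $T$ with $\rho(T),s(T)\le r/100$. Let $\rho_*=\max_{[0,T]}\rho$. Integration from $\tau$ to $T$ and the Cauchy--Schwarz inequality give
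$$|\rho(\tau)-s(\tau)|\le\frac{5r}{100}+\ep_1r+\ep_1\sqrt{r\rho_*},\qquad0\le\tau\le T.$$
This shows first that $\rho_*\le2r$, and then that \eqref{eq:rho-s} holds.

On $\Gamma_k$ we now have $0.15r\le\rho\le1.1r$. In particular, \eqref{eq:kappa} applies there, and the parameter intervals corresponding to $r/4\le s\le r$ and to $r/2\le s\le r$ have lengths comparable to $1$. Hence
$$\zeta(z_k)\lesssim\zeta_k(x),\qquad\int_{\Gamma_k}\kappa\,d\tau\lesssim\beta+\zeta_k(x).$$
Moreover $0.4r\le\rho(z_k)\le1.1r$ and $|z_k-x|\le r$, so $|b_k^x(x)|\le3r$. By \eqref{eq:ode},
$$\Big|\frac d{d\tau}b_{\Gamma(\tau)}(x)\Big|=|\rho'+\rho+\nu'\cdot(x-\Gamma)|\le3r\kappa\quad\text{on }\Gamma_k.$$
Since $|\nu'|\le\kappa$ and $z_k,z_{k+1}\in\Gamma_k$, we obtain (b).

Finally, a steep point $w\in W(z_k)$ satisfies $|w-x|<Kr$ and $\rho(w)\ge r/20$, so it is admissible. Splitting the integral which defines $a(z_k)$ into its steep and shallow parts, we get $a(z_k)\lesssim\beta+\zeta_k(x)$. Condition (c) now follows from Lemma \ref{lem:coh}.
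\end{proof}

\section{Rectifiability and a counterexample}

\begin{nonsec}{\bf Proof of Theorem \ref{thm:main}.}
Suppose that $\mu|_Z$ is not $m$-rectifiable. Remove from $Z$ a countable union of Lipschitz images of $\R^m$ of the largest possible $\mu|_Z$-measure. We are left with a Borel set $S$ such that $\mu(S)>0$ and $S$ meets every Lipschitz image of $\R^m$ in a $\mu$-null set.

Take $\ep$ from Lemma \ref{lem:Reif}, and choose $0<\ep_1\le1/100$ with $6C_1^2\ep_1^2\le\ep^2$. Put
$$H=\max\{2/\ep,2K\},\qquad\tilde K=K+4H,\qquad\tilde\beta_k=\beta_k^{\tilde K}.$$
We write $\mu^*$ for the outer measure. By Lemmas \ref{lem:traj} and \ref{lem:beta} (2), for a sufficiently large $k_0$ with $8\tilde Kr_{k_0}\le1$ there is a set $E\subset S$ with $\mu^*(E)>0$ which satisfies the hypothesis of Lemma \ref{lem:planes} and
\begin{equation}\label{eq:E}
\sum_{k\ge k_0}\tilde\beta_k(x)^2L_k(x)^{-1/4}\le1,\qquad x\in E.
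\end{equation}
Conditions (a), (b) and (c) of Lemma \ref{lem:Reif} then hold for points of $E$, provided that each point $x$ is used on a range of indices $k\ge k_0$ for which $\sum\beta_k(x)^2\le\ep_1^2$.

We first dispose of the points $x\in E$ with $\sum_k\beta_k(x)^2<\infty$. They can be divided into countably many sets $X$ such that, for some $k_1\ge k_0$ and all $x,y\in X$,
$$\sum_{k\ge k_1}\beta_k(x)^2\le\ep_1^2,\qquad|x-y|\le r_{k_1},\qquad\nu_{k_1}^x\cdot\nu_{k_1}^y\ge0.$$
Lemma \ref{lem:Reif}, with large $k(x)$, embeds every finite subset of $X$. A diagonal argument on a countable dense subset gives a $2$-bi-Lipschitz embedding of $X$ into $\R^m$, whose inverse has a Lipschitz extension to $\R^m$. Hence $X$ is a $\mu$-null set. We may therefore assume that $\sum_k\beta_k(x)^2=\infty$ on $E$.

Next we construct a tree of balls and sets $E=E_0\supset E_1\supset\cdots$ with $\mu^*(E_g)>\mu^*(E)/2$. Each ball $B$ will have its centre in $E$ and radius $4Hr_{k(B)}$ for an integer $k(B)\ge k_0$, and the balls $\frac12B$, $B\in\cB_g$, will cover $E_g$. For $\cB_0$ we take any such finite family with $k(B)=k_0$.

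Suppose that $\cB_g$ and $E_g$ are given. For $x\in E_g$ choose $B^x\in\cB_g$ with $x\in\frac12B^x$, and let $l(x)$ be the least integer such that
\begin{equation}\label{eq:stop}
\sum_{k(B^x)<k\le l(x)}\beta_k(x)^2>\ep_1^2.
\end{equation}
The outer measure is continuous along increasing sequences of sets. So for large $l_g$ the set $E_{g+1}=\{x\in E_g:l(x)\le l_g\}$ satisfies $\mu^*(E_{g+1})>\mu^*(E)/2$. From the balls $\Bb(x,Hr_{l(x)})$, $x\in E_{g+1}$, select a maximal disjoint family, taking larger balls first. This family is finite, and the doubled balls cover $E_{g+1}$. For each selected $x$ we put $B=\Bb(x,4Hr_{l(x)})$ in $\cB_{g+1}$, with $k(B)=l(x)$ and parent $B^x$. Since $l(x)>k(B^x)$, the parent contains $B$ and has at least twice its radius.

Let us check the hypotheses of Theorem \ref{thm:tree}. In every generation $g\ge1$ the balls $\frac14B$ are disjoint. Fix a parent $B'$ and put $k_1=k(B')+1$. It has a bounded number of children with $l(x)=k_1$, and we let each of them form a group. We divide the other children into a bounded number of groups in which the centres satisfy $|x-y|\le r_{k_1}$ and $\nu_{k_1}^x\cdot\nu_{k_1}^y\ge0$. Lemma \ref{lem:Reif} applies to each group with $k(x)=l(x)-1$. Indeed, (a), (b) and (c) hold by the minimality of $l(x)$, and distinct centres satisfy $|x-y|>Hr_{l(x)}\ge r_{k(x)}/\ep$.

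It remains to prove \eqref{eq:sum}. Let $B\in\cB_g$, $g\ge1$, have centre $x$ and ancestors $B_0\supset\dots\supset B_g=B$. For $k(B_{j-1})<k\le k(B_j)$ we have $|x-x_{B_j}|\le4Hr_k$, and hence $\beta_k(x_{B_j})\le\tilde\beta_k(x)$. By \eqref{eq:stop} and \eqref{eq:E},
$$g\ep_1^2\le\sum_{k_0<k\le k(B)}\tilde\beta_k(x)^2\le L_{k(B)}(x)^{1/4}.$$
The minimality in \eqref{eq:stop} also shows that $\beta_{k(B)}(x)>0$. Since $H\ge2K$, Lemma \ref{lem:beta} (1) gives
$$\mu(\tfrac14B)\gtrsim r_B^m\,g^{2(p-1)}\ge r_B^m\,g^{2m}.$$
The balls $\frac14B$, $B\in\cB_g$, are disjoint and lie in $B(0,2)$. Thus $\sum_{B\in\cB_g}r_B^m\lesssim g^{-2m}\mu(B(0,2))$, and \eqref{eq:sum} follows.

By Theorem \ref{thm:tree}, the restriction of $\mu$ to the limit set $Y$ is $m$-rectifiable, so $\mu(S\cap Y)=0$. On the other hand, the compact sets $\bigcup_{B\in\cB_g}B$ decrease to $Y$ and contain $E_g\subset S$. Hence $\mu(S\cap Y)\ge\mu^*(E)/2>0$, a contradiction. \hfill$\Box$
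\end{nonsec}

For $p\le n$, a cube can be replaced by a fine grid of very small cubes without much loss of capacity. This effect is familiar from the homogenization of perforated domains \cite{CM}. We obtain our example by repeating it on a sparse sequence of scales.

\begin{nonsec}{\bf Proof of Theorem \ref{thm:sharp}.}
Put $q=1/(p-1)$. We start from a closed cube of side $s_0=1$. Given the cubes of generation $j$, of side $s_j$, we divide each of them into congruent cubic cells of side $h_{j+1}$. In each cell we keep the concentric closed cube of side $s_{j+1}$, where
\begin{equation}\label{eq:side}
\int_{s_{j+1}}^{h_{j+1}}t^{(p-n)q}\,\frac{dt}t=h_{j+1}^{(1/2-n)q}.
\end{equation}
This is possible because the integral diverges at $0$. Since $p>1/2$, we have $s_{j+1}/h_{j+1}\to0$ as $h_{j+1}\to0$. We take $h_{j+1}$ so small that
$$s_{j+1}\le\frac{h_{j+1}}{4n},\qquad\big(h_{j+1}^{1/2}s_j^{-n}\big)^q\le2^{-j}.$$
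Let $F$ be the resulting Cantor set.

We first show that every point of $F$ is regular for the Dirichlet problem in the complement. Let $Q$ be a cube of generation $j$, and let $\eta$ be the probability measure on $F\cap Q$ which gives the same mass $\eta_i$ to all subcubes of generation $i\ge j$. Then $\eta_i\le(h_i/s_{i-1})^n$ for $i>j$. We estimate the Wolff potential
$$\int_0^{4ns_j}\big(t^{p-n}\eta(B(y,t))\big)^q\,\frac{dt}t.$$
For $s_i\le t\le h_i$, $i>j$, we have $\eta(B(y,t))\lesssim\eta_i$, and by \eqref{eq:side} this range contributes $O(2^{-i})$. For $h_{i+1}\le t\le s_i$ we have $\eta(B(y,t))\lesssim\eta_i(t/s_i)^n$, and the contribution is $O((\eta_is_i^{p-n})^q)$. If $i>j$, this is again $O(2^{-i})$ by \eqref{eq:side}. The range $t\ge s_j$ contributes $O(s_j^{(p-n)q})$. Hence the potential is $O(s_j^{(p-n)q})$ for all $y$.

Wolff's inequality \cite[Theorem 4.5.2]{AH} bounds the energy of $\eta$ by the integral of this potential. After scaling, it shows that the $p$-capacity of $F\cap Q$ relative to $B(x,2ns_j)$ is at least $cs_j^{n-p}$ for $x\in Q$. Thus the Wiener integral diverges at every point of $F$, and these points are regular \cite[Ch.~6]{HKM}.

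Let $D$ be an open ball containing $F$, and let $1-u$ be the $p$-capacitary potential of $F$ in $D$. Then $u$ is continuous, $0\le u\le1$ and $\{u=0\}=F$. The associated measure $\mu$ is non-zero by the minimum principle. For $0\le\varphi\in C_0^\infty(D)$, formula \eqref{eq:mu} and Caccioppoli's inequality give
$$\int\varphi^p\,d\mu\le p\,\|\varphi\nabla u\|_p^{p-1}\|\nabla\varphi\|_p\lesssim\|\nabla\varphi\|_p^p.$$
By \eqref{eq:side} and the formula for the capacity of a spherical ring, the $p$-capacity of a cube of generation $j\ge1$ relative to its cell is $O(h_j^{n-1/2})$. Therefore $\mu(B(y,h_j))\lesssim h_j^{n-1/2}$ for every $y$.

A given Lipschitz image of $[0,1]^{n-1}$ is covered by $Ch_j^{1-n}$ balls of radius $h_j$, with $C$ independent of $j$. Its measure is at most $C'h_j^{1/2}$, which tends to $0$. \hfill$\Box$
\end{nonsec}

\begin{nonsec}{\bf Open problem.}
The set $F$ above is very thin at some scales. Theorem \ref{thm:A} remains true for $p=n$ when the boundary is uniformly fat in the sense of $n$-capacity \cite{ALV}. For $n=2$, the snowflake shows that Theorem \ref{thm:main} has no such extension. Is the $n$-harmonic measure $(n-1)$-rectifiable when $n\ge3$ and the boundary is uniformly fat?
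\end{nonsec}

\end{document}
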